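# Quadrics and higher syzygies of general abelian varieties of type $(1,\dots,1,d)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the homogeneous ideal of a general complex abelian variety of dimension $g$ and type $(1,\dots,1,d)$ is generated by quadrics if $d\ge3\cdot2^g-2$. This extends a theorem of Gross and Popescu (Math. Ann. **310** (1998), 333–377) from surfaces to all dimensions. The bound is optimal for $g=2,3,4$, and asymptotically optimal as $g\to\infty$. We also prove that, for every fixed $p$, property $N_p$ holds if $d\ge2^{g+C_p\sqrt g}$. Consequently, the smallest degree from which on $N_p$ holds has exponential growth rate $2$, whatever $p$ is. The sufficient conditions known so far had growth rate at least $p+2$.

## 1. Introduction

The subject of this paper is the following problem. All varieties are defined over $\mathbb C$.

**Problem.** *For $g\ge2$ and $p\ge0$, let $d_p(g)$ be the smallest integer such that a general polarized abelian variety $(X,L)$ of dimension $g$ and type $(1,\dots,1,d)$ has property $N_p$ for all $d\ge d_p(g)$. How fast does $d_p(g)$ grow with $g$?*

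Here, $N_0$ means that $L$ defines a projectively normal embedding, and $N_1$ means that in addition the homogeneous ideal is generated by quadrics. Property $N_p$ requires linear syzygies up to the $p$-th step of the resolution (see Section 2).

For powers of an ample line bundle, Pareschi [16] proved that $L^{p+3}$ has property $N_p$. Primitive polarizations were studied, among others, by Debarre, Hulek and Spandaw [4], Iyer [10], Lazarsfeld, Pareschi and Popa [14], and Jiang [11]. Gross and Popescu [8] proved $d_1(2)=10$; for higher syzygies of surfaces see Rojas [17]. The closest earlier result in arbitrary dimension is Ito's bound [9, Theorem 1.3],
$$d_p(g)\le 1+(p+2)+\dots+(p+2)^g.\tag{1.1}$$
For $p=0$ this is an equality, as Fuentes García [6] had conjectured. For $p\ge1$ it leaves the exponential growth rate undetermined between $2$ and $p+2$.

The proof of (1.1) uses the basepoint-freeness threshold $\beta(L)$ of Jiang and Pareschi [12], and Caucci's theorem [3] that $\beta(L)<1/(p+2)$ implies $N_p$. Since $\beta(L)\ge d^{-1/g}$ always holds, this criterion never applies when $d\le(p+2)^g$. We show that $N_p$ nevertheless holds far below this barrier when $g$ is large. Namely, for $p\ge1$,
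$$(p+2)\left(2^g-p\left(\tfrac32\right)^g\right)\le d_p(g)\le 2^g\,(4p+12)^{(p+1)\lceil\sqrt g\rceil},\tag{1.2}$$
so that the growth rate is $2$ for every $p$. For quadrics we obtain the more precise bound
$$d_1(g)\le3\cdot2^g-2,\tag{1.3}$$
with equality for $g=2,3,4$. For example, a general abelian threefold of type $(1,1,d)$ has property $N_1$ if and only if $d\ge22$, whereas (1.1) requires $d\ge40$. We do not determine the exact value of $d_p(g)$ for $p\ge2$, or for $p=1$ and $g\ge5$.

The proofs are arranged as follows. In Section 2 we recall the translation of $N_p$ into the vanishing of cohomology groups. In Section 3 we describe the degeneration of theta functions on which both upper bounds rest. In Section 4 we prove (1.3), see Theorem 3. There the cubic generators of the ideal are controlled by a vector bundle of rank two, and the bound is read off from its determinant. In Section 5 we generalize the vanishing problem by introducing translation parameters. The generalized problem admits an induction on the dimension (Proposition 4), which leads to Theorem 5. Section 6 contains the lower bounds, and the results are collected in Theorem 7. Auxiliary results are given in the Appendix.

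## 2. Transformation of the Problem into a vanishing problem

Write $R_a=H^0(X,L^a)$ and $V=R_1$. The Koszul group $K_{i,j}$ is the cohomology of
$$\textstyle\bigwedge^{i+1}V\otimes R_{j-1}\to\bigwedge^iV\otimes R_j\to\bigwedge^{i-1}V\otimes R_{j+1}.$$
Property $N_p$ means that $K_{i,j}=0$ for $0\le i\le p$ and $j\ge2$.

We denote points of $X^{1+r}$ by $(x_0,\dots,x_r)$, and we let $D_r$ be the union of the diagonals $\{x_j=x_0\}$, $1\le j\le r$. If $L$ is base point free and $M_L=\ker(V\otimes\mathcal O_X\to L)$, then projection to $x_0$ and the Künneth formula give
$$H^1\big(X^{1+r},\mathcal I_{D_r}\otimes(L^a\boxtimes L^{\boxtimes r})\big)=H^1(X,M_L^{\otimes r}\otimes L^a).\tag{2.1}$$
The following criterion goes back to Green [7]; see also [14].

**Proposition 1.** *Let $g\ge2$.*

1. *If the left-hand side of (2.1) vanishes for $1\le r\le p+1$ and $1\le a\le g$, then $L$ has property $N_p$.*
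2. *If one polarized abelian variety of a given type has property $N_p$, then so does the general one. The same holds for the vanishing of any single $K_{i,j}$.*

*Proof.* Suppose first that $L$ is base point free. Then $K_{i,j}$ embeds in $H^1(\bigwedge^{i+1}M_L\otimes L^{j-1})$. The sequences
$$0\to\textstyle\bigwedge^{k+1}M_L\to\bigwedge^{k+1}V\otimes\mathcal O_X\to\bigwedge^kM_L\otimes L\to0$$
show that for $j\ge g+2$ this group embeds in an $H^{g+1}$, and therefore vanishes.

*ad* (1). The case $r=1$, $a=2$ says that $V\otimes R_2\to R_3$ is surjective. Since $L^3$ is base point free, so is $L$. Now use (2.1) and the fact that $\bigwedge^rM_L$ is a direct summand of $M_L^{\otimes r}$.

*ad* (2). The spaces $R_a$ form vector bundles in families, so $K_{i,j}=0$ is a Zariski open condition. Property $N_p$ amounts to base point freeness and finitely many such conditions. The moduli space is irreducible. $\square$

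## 3. A one-parameter family of theta rings

The goal of this section is to write down a degeneration of the multiplication of theta functions. It is an instance of Mumford's construction [15, 1]. Related degenerations were applied to very ampleness in [4], and to the equations of surfaces in [8]. We need only the multiplication table, which we derive directly. For standard facts about theta functions we refer to [2].

Fix $d$, and write $\mathbf e(t)=\exp(2\pi it)$. For a symmetric $b\times b$ matrix $\Omega$ with positive definite imaginary part, let
$$B=\mathbb C^b/(\Omega\mathbb Z^b+D\mathbb Z^b),\qquad D=\operatorname{diag}(d,1,\dots,1).\tag{3.1}$$
We identify $t\in\mathbb R$ with $(t,0,\dots,0)$. In this way $\mathbb T=\mathbb R/d\mathbb Z$ is a subgroup of every such $B$. For $a\ge1$ and $u\in\mathbb T$, let $L_{a,u}$ be the line bundle whose sections are the $D\mathbb Z^b$-periodic functions with
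$$f(x+\Omega k)=\mathbf e\left(-\tfrac a2\,k\cdot\Omega k-a\,k\cdot x-k_1u\right)f(x),\qquad k\in\mathbb Z^b.\tag{3.2}$$
Then $L=L_{1,0}$ has type $(1,\dots,1,d)$. Its translate by $u$ is $L_{1,u}$, and $L_{a,u}\otimes L_{a',u'}=L_{a+a',u+u'}$.

Let $h\ge1$ and $\Lambda=\mathbb Z^h$, and put
$$Q(v)=\sum_iv_i^2+\sum_{i<j}(v_i-v_j)^2,\qquad \mathcal N=\{0,1\}^h\cup\{0,-1\}^h.$$
Thus $|\mathcal N|=2^{h+1}-1$. A finite multiset in $\Lambda$ is a *clique* if all differences of its elements lie in $\mathcal N$. By Lemma A3 there is exactly one clique $\kappa_a(m)$ with $a$ elements and sum $m$. It is also the unique multiset of this size and sum that minimizes $\sum Q(v)$. In particular, $\kappa_a(m+al)=\kappa_a(m)+l$.

Choose $z\in\mathbb R^h$ and a symmetric $h\times h$ matrix $T_0$ with positive definite imaginary part. Write $Q$ also for the symmetric matrix of the form $Q$. For $\operatorname{Im}\zeta\ge0$, let $X_\zeta$ be the abelian variety (3.1) of dimension $b+h$ belonging to
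$$\begin{pmatrix}\Omega&Z\\ Z^t&T\end{pmatrix},\qquad T=T_0+\zeta Q,\tag{3.3}$$
where $Z$ has first row $z$ and all other rows zero. We use coordinates $(x,y)\in\mathbb C^b\times\mathbb C^h$, and we set
$$q=\mathbf e(\zeta/2),\qquad c_a(m)=\prod_{v\in\kappa_a(m)}\mathbf e\left(\tfrac12v\cdot Tv\right).$$

**Proposition 2.** (1) *The sections of $L_{a,u}$ on $X_\zeta$ are the series*
$$\sum_{m\in\Lambda}c_a(m)\,\mathbf e(m\cdot y)\,\varphi_m(x),\tag{3.4}$$
*where $\varphi_m$ is a section of $L_{a,u+m\cdot z}$ on $B$ and*
$$\varphi_{m+al}(x)=\varphi_m(x+l\cdot z),\qquad l\in\Lambda.\tag{3.5}$$
*Thus the $\varphi_m$ with $m\in\{0,\dots,a-1\}^h$ can be chosen freely, and the space of families $(\varphi_m)$ does not depend on $\zeta$.*

(2) *In terms of these families, multiplication is holomorphic in $q$ for $|q|<1$. At $q=0$, the product of families $\varphi^1,\dots,\varphi^k$ of degrees $a_1,\dots,a_k$ has $m$-th member*
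$$\sum\varphi^1_{m_1}\cdots\varphi^k_{m_k},\tag{3.6}$$
*summed over those $m_1+\dots+m_k=m$ for which the multiset union of the $\kappa_{a_i}(m_i)$ is a clique.*

*Proof.* *ad* (1). Expand a section as a Fourier series in $y$. The periods $(\Omega k,k_1z)$ give the transformation law of $\varphi_m$. The periods $(l\cdot z,Tl)$ give (3.5), because
$$c_a(m+al)=c_a(m)\,\mathbf e\left(m\cdot Tl+\tfrac a2\,l\cdot Tl\right).$$

*ad* (2). The term $\varphi^1_{m_1}\cdots\varphi^k_{m_k}$ occurs with the coefficient $\prod_ic_{a_i}(m_i)/c_{a_1+\dots+a_k}(m)$. By Lemma A3, this is a constant times a nonnegative integral power of $q$. The exponent is zero exactly when the union is a clique, and then the coefficient is $1$. The sum converges absolutely for $|q|=1$, hence uniformly for $|q|\le1$. $\square$

## 4. Generation by quadrics

In this section we take $B$ to be an elliptic curve. The limit of the Koszul complex then comes from a complex of sheaves on a symmetric product. The use of Hilbert schemes and symmetric products for Koszul cohomology is due to Voisin [18]; see also Ein and Lazarsfeld [5].

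**Theorem 3.** *Let $g\ge2$ and $d\ge3\cdot2^g-2$. Then a general polarized abelian variety of dimension $g$ and type $(1,\dots,1,d)$ has property $N_1$.*

*Proof.* By Propositions 1 and A1, it suffices to find one example with $K_{1,2}=0$. Take $B=E$ of dimension $1$ and $h=g-1$. Choose $z$ so that $z_1,\dots,z_h,d$ are linearly independent over $\mathbb Q$. By Proposition 2 and semicontinuity, it suffices to show that
$$\textstyle\bigwedge^2V\otimes V\to V\otimes R_2\to R_3\tag{4.1}$$
is exact for the multiplication (3.6). We do this in four steps.

*Step 1. A complex of sheaves.* We have $V=H^0(E,L)$, with $\deg L=d$. Call $x,x'\in E$ *adjacent* if $x'-x=v\cdot z$ for some nonzero $v\in\mathcal N$. By the choice of $z$, the vector $v$ is unique, and pairwise adjacent points come from a clique.

An element of $\bigwedge^2V\otimes V$ is a section $\Phi(x_1,x_2,x_3)$ of $\mathcal L=L^{\boxtimes3}$ that is alternating in $x_1,x_2$. By (3.6), its image in $V\otimes R_2$ has the components
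$$\alpha(y;x)=\Phi(y,x,x),\qquad \gamma(y;x,x')=\Phi(y,x,x')+\Phi(y,x',x),$$
where $\{x,x'\}$ runs through the adjacent pairs. The image in $R_3$ of an arbitrary pair $(\alpha,\gamma)$ has the components
$$\alpha(x;x),\qquad\alpha(x';x)+\gamma(x;x,x'),\qquad\gamma(x;x',x'')+\gamma(x';x,x'')+\gamma(x'';x,x'),\tag{4.2}$$
where $x,x',x''$ are pairwise adjacent. Totally alternating sections map to zero. Hence we may restrict to the complementary summand, on which the cyclic sum of $\Phi$ vanishes.

Let $\pi:E^3\to Y=E^3/S_3$ be the quotient map. The variety $Y$ is smooth, and all the maps above are $\mathcal O_Y$-linear. They therefore come from a complex
$$\mathcal F\to\mathcal A\oplus\mathcal B\to\mathcal C\tag{4.3}$$
on $Y$, with the following terms.

- $\mathcal F\subset\pi_*\mathcal L$ is the direct summand of rank $2$ just described.
- $\mathcal A$ is the direct image of the restriction of $\mathcal L$ to $\{x_3=x_2\}$.
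- $\mathcal B$ is the sum of the corresponding sheaves for the $2^{g-1}-1$ surfaces $\{x_3=x_2+v\cdot z\}$, $0\ne v\in\{0,1\}^h$.
- $\mathcal C$ is the sum of the corresponding sheaves for the curves $\{(x+v_1\cdot z,\,x+v_2\cdot z,\,x+v_3\cdot z):x\in E\}$, one for each clique $\{v_1,v_2,v_3\}$ up to translation.

Let $\mathcal K$ be the kernel of the first map in (4.3).

We need a second complex. Let $\Delta=\sum_{i<j}\{x_i=x_j\}$ and $\mathcal L'=\mathcal L(-\Delta)$. The kernel of $\mathcal F\to\mathcal A$ is $\mathcal F'=\mathcal F\cap\pi_*\mathcal L'$, which is a direct summand of $\pi_*\mathcal L'$. Define $\mathcal B'\subset\mathcal B$ by using $\mathcal L'$ in place of $\mathcal L$. Let $\mathcal C'$ be the part of $\mathcal C$ belonging to cliques of three distinct vectors. The corresponding curves are disjoint from $\Delta$, so $\mathcal L=\mathcal L'$ on them. We obtain a complex
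$$0\to\mathcal K\to\mathcal F'\to\mathcal B'\to\mathcal C'.\tag{4.4}$$

*Step 2. The complexes (4.3) and (4.4) are exact.* We check this on analytic stalks at $\xi\in Y$, after trivializing $L$ near the points of $\xi$. When constructing a preimage we need not impose the cyclic condition, since the totally alternating part can be subtracted afterwards.

First let $\xi$ consist of three distinct points. For $(i,j,k)$ a cyclic permutation of $(1,2,3)$, put $b_i=\Phi(x_i,x_j,x_k)+\Phi(x_i,x_k,x_j)$. This identifies $\mathcal F_\xi$ with the module of triples of germs satisfying $b_1+b_2+b_3=0$. We have $\mathcal A_\xi=0$. For each adjacent pair $\{x_j,x_k\}$, the map to $\mathcal B_\xi$ reduces $b_i$ modulo the local equation $\lambda_i$ of this adjacency.

If there are at most two adjacent pairs, this map is surjective. If there are three, the next map is the sum of the $b_i$ modulo $(\lambda_1,\lambda_2,\lambda_3)$. An element of its kernel can be represented by a triple with sum zero, so we have exactness. At such a point $\xi$ the two complexes coincide.

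Next let $\xi$ be a triple point. Then $\mathcal B_\xi=0$. A germ $\alpha$ with $\alpha(x;x)=0$ is the image of $\Phi=\alpha(x_1;x_3)-\alpha(x_2;x_3)$.

Finally let $\xi$ consist of a double point and a simple point. We use variables $x,x_1,x_2$ near the former and $y$ near the latter. A germ $\Phi$ consists of an arbitrary germ $\Phi(y,x_1,x_2)$ and a germ $\Phi(x_1,x_2,y)$ alternating in $x_1,x_2$. The first of these maps onto $\mathcal A_\xi$. This settles the case where the two points are not adjacent.

If they are adjacent, translate the coordinate $y$ so that the adjacency reads $y=x$. Then $\gamma$ is a germ $\gamma(x_1;x)$. Given an element of the kernel of (4.2), we may subtract an image and assume $\alpha=0$. The condition now says $\gamma=(x_1-x)\tilde\gamma(x_1,x)$, which is exactly the condition $\gamma\in\mathcal B'_\xi$. A preimage in $\mathcal F'_\xi$ is obtained from
$$\Phi(y,x_1,x_2)=0,\qquad\Phi(x_1,x_2,y)=(x_1-x_2)\,\tilde\gamma(x_1+x_2-y,\,y).$$
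This proves exactness of both complexes.

*Step 3. The determinant of $\mathcal K$.* At points of their supports, the sheaves $\mathcal F',\mathcal B',\mathcal C'$ have depth $3,2,1$, and any subsheaf of $\mathcal C'$ has depth at least $1$. By (4.4), $\mathcal K$ has depth $3$. It is thus a vector bundle of rank $2$.

Evaluation at $(x_1,x_2,x_3)$ and $(x_2,x_3,x_1)$ gives a map $\pi^*\mathcal F\to\mathcal L^{\oplus2}$, which is an isomorphism outside $\Delta$. A transposition has eigenvalues $1$ and $-1$ in the two-dimensional irreducible representation of $S_3$. Hence the determinant of this map vanishes simply along each component of $\Delta$. Writing numerical classes additively, we get $\pi^*\det\mathcal F\equiv2\mathcal L-\Delta$.

Each of the $2^{g-1}$ surfaces $S$ occurring in $\mathcal A\oplus\mathcal B$ satisfies $\pi^*\pi_*[S]=\sum_{w\in S_3}w(S)\equiv2\Delta$. The support of $\mathcal C$ has codimension $2$. Since $\pi^*\omega_Y\equiv-\Delta$, the line bundle $P=\det\mathcal K\otimes\omega_Y^{-1}$ satisfies
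$$\pi^*P\equiv2\mathcal L-2^g\Delta.\tag{4.5}$$

*Step 4. $H^1(Y,\mathcal K)=0$.* As $\mathcal K$ has rank $2$, Serre duality gives
$$H^1(Y,\mathcal K)^\vee\cong H^2(Y,\mathcal K\otimes P^{-1}).$$
By (4.5), the inverse of $\mathcal L'\otimes\pi^*P^{-1}$ has class $\mathcal L-(2^g-1)\Delta$. Up to a positive factor, its Hermitian form is
$$d\sum_i|x_i|^2-(2^g-1)\sum_{i<j}|x_i-x_j|^2.$$
This is positive definite, since $d>3(2^g-1)$. On any translate of an abelian subvariety of $E^3$, the bundle $\mathcal L'\otimes\pi^*P^{-1}$ therefore has cohomology only in the top degree. Hence
$$H^2(\mathcal F'\otimes P^{-1})=H^1(\mathcal B'\otimes P^{-1})=H^0(\mathcal C'\otimes P^{-1})=0,$$
and (4.4) yields $H^2(\mathcal K\otimes P^{-1})=0$.

It follows that (4.3) remains exact on global sections. This is the exactness of (4.1). $\square$

## 5. A generalized vanishing problem

The goal of this section is to verify the hypothesis of Proposition 1(1). The statement for $D_r$ alone does not reproduce itself under degeneration, so we consider more general unions of translated diagonals.

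A *pattern* is a function $s$ from a subset $\operatorname{dom}s\subset\{1,\dots,r\}$ to an abelian variety $A$. We identify $s$ with its graph, so that $|s|=|\operatorname{dom}s|$. Two patterns are *compatible* if their union is a pattern. Put
$$Z_s=\{x_j=x_0+s(j)\text{ for all }j\in\operatorname{dom}s\}\subset A^{1+r}.$$
For a finite set $\mathcal S$ of nonempty patterns we use the following notation.

- $Z(\mathcal S)$ is the reduced union of the $Z_s$, $s\in\mathcal S$.
- $\widehat{\mathcal S}$ is the set of all unions of pairwise compatible members of $\mathcal S$, including the empty pattern.
- For $\sigma\in\widehat{\mathcal S}$, $\mathcal J_\sigma\subset\mathcal O_{Z_\sigma}$ is the ideal of the union of the $Z_\tau$ with $\sigma\subsetneq\tau\in\widehat{\mathcal S}$.

A *datum* is a quadruple $(a,u,r,\mathcal S)$ with $a\ge1$, $u\in\mathbb T$ and $0\le r\le p+1$. Here $\mathcal S$ is a finite set of nonempty $\mathbb T$-valued patterns, none of which contains another. The datum is *good on* an abelian variety $B$ of the form (3.1) if
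$$H^1\big(B^{1+r},\mathcal I_{Z(\mathcal S)}\otimes(L_{a,u}\boxtimes L^{\boxtimes r})\big)=0.$$

Let $G'\subset\mathbb T$ be a finite subgroup containing all values of the patterns in $\mathcal S$. Let $h\ge1$, and let $\ell\ge(p+3)^h$ be a prime not dividing $|G'|$. We put
$$z=\frac d\ell\,(1,3,\dots,3^{h-1}),\qquad G=\Lambda\cdot z\subset\mathbb T,\qquad G^0=\mathcal N\cdot z\subset G.\tag{5.1}$$
Thus $G\cong\Lambda/\Lambda_0$ has order $\ell$, where $\Lambda_0=\{l:l\cdot z\in d\mathbb Z\}$. Since $\ell\ge3^h$, the set $\mathcal N$ maps injectively to $G$.

The *descendants* of $(a,u,r,\mathcal S)$ are the following finitely many data. In both cases $u'$ runs through $u+G'+G$, and patterns that properly contain other patterns are discarded.

**(I)** The data $(a,u',r,\mathcal S')$, where $\mathcal S'$ consists of

- the patterns $s+\nu$, with $s\in\mathcal S$ and $\nu:\operatorname{dom}s\to G^0$;
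- the patterns $\sigma+\nu$, with $\emptyset\ne\sigma\in\widehat{\mathcal S}\setminus\mathcal S$ and $\nu:\operatorname{dom}\sigma\to G$.

**(II)** For each nonempty $\sigma\in\widehat{\mathcal S}$, the data $(a+|\sigma|,u',r-|\sigma|,\mathcal S_\sigma)$ on the indices outside $\operatorname{dom}\sigma$. Here $\mathcal S_\sigma$ consists of the patterns $(s\setminus\sigma)+\nu$, where $s\in\mathcal S$ is compatible with $\sigma$, $s\not\subset\sigma$, and $\nu$ is any $G$-valued function on $\operatorname{dom}(s\setminus\sigma)$.

The point of this definition is that a single pattern is multiplied only by the small set $G^0$. The whole group $G$ enters only when patterns are merged, and this can happen only a bounded number of times.

**Proposition 4.** *Consider finitely many data with values in $G'$, and suppose that all their descendants are good on $B$. Then there are $T_0$ and $\zeta$ such that the given data are all good on the variety $X_\zeta$ defined by (3.3) and (5.1).*

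*Proof.* We push the sheaf in question forward to a variety that does not depend on $\zeta$, pass to the limit $q=0$, and recognize the descendants in the limit. We describe the argument for one datum $(a,u,r,\mathcal S)$. The choices of $T_0$ and $\zeta$ will work for finitely many data at once.

*Step 1. A fibration.* Let $\bar B=B/G$. The map $(x,y)\mapsto x$ induces a homomorphism $X_\zeta\to\bar B$ with kernel
$$F=\mathbb C^h/(\mathbb Z^h+T\Lambda_0).$$
The restriction $L_F$ of $L$ is the pull-back of a principal polarization under an isogeny of degree $\ell$. It has type $(1,\dots,1,\ell)$, and all polarized abelian varieties of this type occur as $T$ varies.

A lift $U\subset\mathbb C^b$ of a small open subset of $\bar B$ identifies the preimage of this subset with $U\times F$. It also identifies $L_{a,u}$ there with the pull-back of $L_F^a$. By the computation in Proposition 2, the sections over $U\times F$ are
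$$\sum_{\mu\in\Lambda/a\Lambda_0}\varphi_\mu(x)\,\vartheta^a_\mu(y),\qquad\vartheta^a_\mu(y)=\sum_{m\in\mu}c_a(m)\,\mathbf e(m\cdot y).\tag{5.2}$$
The $\vartheta^a_\mu$ form a basis of $H^0(F,L_F^a)$.

Write $\pi:X_\zeta^{1+r}\to\bar B^{1+r}$ and $\rho:B^{1+r}\to\bar B^{1+r}$ for the projections, and let $\mathcal L=L_{a,u}\boxtimes L^{\boxtimes r}$. Then $\pi_*\mathcal L$ is identified with the fixed vector bundle
$$\mathcal W=\bigoplus_{m\in\{0,\dots,a-1\}^h}\rho_*\big(L_{a,u+m\cdot z}\boxtimes L^{\boxtimes r}\big).\tag{5.3}$$
Each choice of lifts gives a local frame of $\mathcal W$, indexed by $\Lambda/a\Lambda_0\times(\Lambda/\Lambda_0)^r$. In this frame, a section $(\Phi_m)$ has, at the index $(m+al;v_1,\dots,v_r)$, the coordinate
$$\Phi_m(x_0+l\cdot z,\ x_1+v_1\cdot z,\ \dots,\ x_r+v_r\cdot z).\tag{5.4}$$
By (3.2) and (3.5), a change of lifts permutes the coordinates and multiplies them by roots of unity and by one common scalar function. Thus *the transition matrices are scalar functions times constant unitary matrices, and they do not depend on $\zeta$.*

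Since $G'$ injects into $\bar B$, we may regard our patterns as $\bar B$-valued without changing $\widehat{\mathcal S}$. We denote the corresponding subvarieties of $\bar B^{1+r}$ by $\bar Z_\sigma$, and $\mathcal J_\sigma$ will refer to these. Near any point we use *adapted* lifts, for which every $\bar Z_\sigma$ through the point is given by $x_j=x_0+\sigma(j)$ in $\mathbb C^b$. Then locally
$$Z_s=\bar Z_s\times\{y_j=y_0\text{ for }j\in\operatorname{dom}s\}.$$

*Step 2. The first higher direct image vanishes.* For $\sigma\in\widehat{\mathcal S}$, let $\Delta_\sigma\subset F^{1+r}$ be the union of the diagonals $\{y_j=y_0\text{ for }j\in\operatorname{dom}s\}$ over all $s\in\mathcal S$ with $s\subset\sigma$.

Since $\ell\ge\sum_{i=0}^h(p+2)^i$, Proposition A1 allows us to choose $T_0$ so that $\beta(L_F)<1/(p+2)$ at $\zeta=0$. Proposition A2, formula (2.1) and Corollary A5 with $\Sigma=\{0\}$ then give
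$$H^1\big(F^{1+r},\mathcal I_{\Delta_\sigma}\otimes(L_F^a\boxtimes L_F^{\boxtimes r})\big)=0\tag{5.5}$$
at $\zeta=0$. By semicontinuity, (5.5) holds for all $\sigma$ and all $\zeta$ outside a discrete set.

Order $\widehat{\mathcal S}$ by decreasing size, and filter $\mathcal I_{Z(\mathcal S)}$ by successive vanishing on the $\pi^{-1}(\bar Z_\sigma)$. Locally on the base, the quotient belonging to $\sigma$ consists of functions on $\bar Z_\sigma\times F^{1+r}$. These vanish over the zero set of $\mathcal J_\sigma$ and on $\bar Z_\sigma\times\Delta_\sigma$. So this quotient is contained in $\mathcal J_\sigma\boxtimes\mathcal I_{\Delta_\sigma}$.

In fact it equals this sheaf. For, a product $\varphi(x)\psi(y)$ lifts to $\tilde\varphi(x)\psi(y)$, with $\tilde\varphi$ as in Lemma A4(1). The Künneth formula and (5.5) now give
$$R^1\pi_*(\mathcal I_{Z(\mathcal S)}\otimes\mathcal L)=0.$$
It remains to show that $\mathcal K(q)=\pi_*(\mathcal I_{Z(\mathcal S)}\otimes\mathcal L)$ has vanishing $H^1$ for all small $q\ne0$.

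*Step 3. The limit at $q=0$.* The bases (5.2) identify $H^0(L_F^a)\otimes H^0(L_F)^{\otimes r}$ with a fixed vector space $W$. For $s\in\mathcal S$, let $\mu_s(q)$ be the linear map on $W$ that multiplies together the factors with indices in $\{0\}\cup\operatorname{dom}s$. As in Proposition 2, its matrix is holomorphic in $q$. For $q\neq0$ put
$$K_\sigma(q)=\bigcap_{s\in\mathcal S,\ s\subset\sigma}\ker\mu_s(q),\qquad K_\emptyset(q)=W.$$
This is the space of sections vanishing on $\Delta_\sigma$. It defines a subbundle of $\mathcal W|_{\bar Z_\sigma}$, constant in adapted frames, for which we use the same symbol. We have
$$\mathcal K(q)=\{\Phi\in\mathcal W:\ \Phi|_{\bar Z_\sigma}\in K_\sigma(q)\text{ for all }\sigma\in\widehat{\mathcal S}\}.\tag{5.6}$$

On a small punctured disc, the kernel of a matrix holomorphic at $0$ has constant dimension, and it extends across $0$ as a holomorphic map to the Grassmannian. Let $K_\sigma(0)$ be this limit. Inclusions between the $K_\sigma(q)$, and their invariance under the transition matrices, pass to the limit. So (5.6) also defines a sheaf $\mathcal K(0)$.

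By Lemma A4, the $\mathcal K(q)$ form a flat family. By semicontinuity, it suffices to prove $H^1(\mathcal K(0))=0$.

*Step 4. A monomial subsheaf of $\mathcal K(0)$.* Let $s\in\mathcal S$. At $q=0$, the product $\vartheta^a_\mu\prod_{j\in\operatorname{dom}s}\vartheta^1_{\nu_j}$ receives a contribution from each choice of $m\in\mu$ and $v_j\in\nu_j$ for which $\kappa_a(m)$ and the $v_j$ together form a clique. Since $\mathcal N$ injects into $\Lambda/\Lambda_0$, the vector $m$ determines the $v_j$. Hence these choices form at most one orbit under $\Lambda_0$, and the product is zero or a single basis element.

Every basis element occurs, as one sees by splitting the corresponding clique. Therefore $\mu_s(0)$ is surjective, and so
$$K_s(0)=\ker\mu_s(0).$$

If $m\in\{0,\dots,a-1\}^h$, then $l\in\kappa_a(m+al)$ by Lemma A3. Consequently $K_s(0)$ contains the span $K'_s$ of all basis vectors with an index $(m+al;v_1,\dots,v_r)$ such that
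$$(v_j-l)\cdot z\notin G^0\quad\text{for some }j\in\operatorname{dom}s.$$
Put $K'_\emptyset=W$, and $K'_\sigma=0$ for all nonempty $\sigma\in\widehat{\mathcal S}\setminus\mathcal S$. Since no member of $\mathcal S$ contains another, we have $K'_\tau\subset K'_\sigma$ whenever $\sigma\subset\tau$.

Let $\mathcal K'\subset\mathcal K(0)$ be defined by (5.6) with the $K'_\sigma$. By (5.4), a section $(\Phi_m)$ lies in $\mathcal K'$ if and only if each $\Phi_m$ vanishes on $Z(\mathcal S')\subset B^{1+r}$. The descendants (I) are good, and thus
$$H^1(\mathcal K')=0.$$

*Step 5. The quotient $\mathcal K(0)/\mathcal K'$.* The filtrations of Lemma A4 on $\mathcal K'$ and $\mathcal K(0)$ are compatible. So the quotient has a filtration with successive quotients
$$\mathcal J_\sigma\otimes\big(K_\sigma(0)/K'_\sigma\big),\qquad\emptyset\ne\sigma\in\widehat{\mathcal S}.$$
By the description of the transition matrices in Step 1, the orthogonal projections of $W$ onto $K_\sigma(0)$ and $K'_\sigma$ define holomorphic endomorphisms of $\mathcal W|_{\bar Z_\sigma}$. Hence $K_\sigma(0)/K'_\sigma$ is isomorphic to a direct summand of $\mathcal W|_{\bar Z_\sigma}$. It is therefore enough to show
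$$H^1(\mathcal J_\sigma\otimes\mathcal W)=0.\tag{5.7}$$

The map $\rho$ is finite and étale, and $\rho^{-1}(\bar Z_\sigma)$ is the disjoint union of the $Z_{\sigma+\nu}$ with $\nu:\operatorname{dom}\sigma\to G$. Each of these is a copy of $B^{1+r-|\sigma|}$. On it, $\rho^*\mathcal J_\sigma$ is the ideal of $Z(\mathcal S_\sigma)$. The line bundles in (5.3) restrict to bundles $L_{a+|\sigma|,u'}\boxtimes L^{\boxtimes(r-|\sigma|)}$ with $u'\in u+G'+G$. By the projection formula, (5.7) follows from the goodness of the descendants (II).

Thus $H^1(\mathcal K(0))=0$. Choosing $\operatorname{Im}\zeta$ large, with $\zeta$ outside the discrete set of Step 2, completes the proof. $\square$

We now iterate Proposition 4.

**Theorem 5.** *Let $p\ge0$, and write $g-1=h_1+\dots+h_n$ with positive integers $h_k$. Let $\ell_1,\dots,\ell_n$ be distinct primes with $\ell_k\ge(p+3)^{h_k}$. Put $w_k=2^{h_k+1}-1$ and*
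$$t=\sum_{\substack{J\subset\{1,\dots,n\}\\|J|\le p}}\ \prod_{k\in J}(\ell_k-w_k)\prod_{k\notin J}w_k.\tag{5.8}$$
*If $d>(p+2)t$, then a general polarized abelian variety of dimension $g$ and type $(1,\dots,1,d)$ has property $N_p$.*

*Proof.* Let $G_k^0\subset G_k\subset\mathbb T$ be given by (5.1) for $(h_k,\ell_k)$. The sum of the $G_k$ is direct. The *defect* of an element of $G_1\oplus\dots\oplus G_k$ is the number of indices $i$ for which its $i$-th component lies outside $G_i^0$.

Call $(a,u,r,\mathcal S)$ *admissible of level $k$* if every value of every $s\in\mathcal S$ lies in $G_1\oplus\dots\oplus G_k$ and has defect at most
$$p-r+|s|.\tag{5.9}$$

*Step 1. Descendants are admissible.* Take an admissible datum of level $k-1$, and form its descendants with $G'=G_1\oplus\dots\oplus G_{k-1}$ and $G=G_k$. We check that they are admissible of level $k$.

For the patterns $s+\nu$ in (I), the defects do not change. For a pattern $\sigma+\nu$ in (I), each value of $\sigma$ is a value of some $s\in\mathcal S$ with $s\subsetneq\sigma$. So the new defect is at most $p-r+|s|+1\le p-r+|\sigma|$.

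In (II) we have $\sigma\not\subset s$. Otherwise $s$ would contain a member of $\mathcal S$ that is contained in $\sigma$, and would have to equal it, contrary to $s\not\subset\sigma$. So the new defect is at most
$$p-r+|s|+1\le p-r+|s\cup\sigma|=p-(r-|\sigma|)+|s\setminus\sigma|,$$
as required.

*Step 2. Admissible data of level $n$ are good on every elliptic curve $E$.* Since $|s|\le r$, all values lie in the set $\Sigma$ of elements of defect at most $p$. We have $|\Sigma|=t$.

By Corollary A5, it suffices to consider certain line bundles on $E^{1+r'}$, $r'\le p+1$. Up to a positive factor, their Hermitian forms are
$$a'd\,|x_0|^2+d\sum_{j=1}^{r'}|x_j|^2-t\sum_{j=1}^{r'}|x_j-x_0|^2,\qquad a'\ge1.$$
The last sum is at most $(r'+1)\sum_{j=0}^{r'}|x_j|^2$, and $d>(p+2)t$. Hence these line bundles are ample, and their $H^1$ vanishes.

*Step 3. Conclusion.* We claim that any finite set of admissible data of level $k$ is good on some variety (3.1) of dimension $1+h_{k+1}+\dots+h_n$. For $k=n$ this is Step 2. The passage from $k$ to $k-1$ is provided by Step 1 and Proposition 4.

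For $k=0$, take the data $(a,0,r,\mathcal S)$ with $1\le a\le g$ and $1\le r\le p+1$, where $\mathcal S$ consists of the $r$ one-element patterns $j\mapsto0$. They are admissible, and $Z(\mathcal S)=D_r$. Proposition 1 now gives the assertion. $\square$

## 6. Lower bounds and the growth of $d_p(g)$

In this section we compare Theorems 3 and 5 with necessary conditions. These hold for all abelian varieties of the given type.

**Proposition 6.** *Let $p\ge1$, and suppose that $(X,L)$ has dimension $g\ge2$, type $(1,\dots,1,d)$ and property $N_p$.*

1. *We have $d\ge(p+2)\big(2^g-p(3/2)^g\big)$.*
2. *If $g=2$, then $d\ge10$. If $g=3$, then $d\ge22$. If $g=4$, then $d\ne45$.*

*Proof.* We have $\dim R_a=a^gd$. Surjectivity of $\operatorname{Sym}^2V\to R_2$ gives $d\ge2^{g+1}-1$.

*ad* (1). We may assume $p\le2^g$, since otherwise the bound is negative. Then $d-p+1\ge2^g$. The map $\bigwedge^{p+1}V\otimes V\to\bigwedge^pV\otimes R_2$ kills $\bigwedge^{p+2}V$. Thus $K_{p,2}=0$ implies
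$$\binom dp2^gd\le(p+1)\binom{d+1}{p+2}+\binom d{p-1}3^gd.$$
Dividing by $d\binom dp$, we obtain
$$2^g\le\frac{(d+1)(d-p)}{(p+2)d}+\frac{p\,3^g}{d-p+1}\le\frac d{p+2}+p\left(\frac32\right)^g.$$

*ad* (2). Under $N_1$, the complex
$$0\to\textstyle\bigwedge^3V\to\bigwedge^2V\otimes V\to V\otimes R_2\to R_3\to0$$
has $K=K_{2,1}$ as its only cohomology. So an automorphism $\psi$ of the graded ring $\bigoplus R_a$ satisfies
$$\operatorname{tr}(\psi|K)=\tfrac13\big(\operatorname{tr}(\psi|V)^3-\operatorname{tr}(\psi^3|V)\big)-\operatorname{tr}(\psi|V)\operatorname{tr}(\psi|R_2)+\operatorname{tr}(\psi|R_3).\tag{6.1}$$
In particular, $\dim K=d\chi/3$, where
$$\chi=d^2-3\cdot2^gd+3^{g+1}-1.$$
This is negative for $g=2$, $7\le d\le9$, and for $g=3$, $15\le d\le19$. It remains to exclude $(g,d)=(3,20)$, $(3,21)$ and $(4,45)$.

After a translation we may assume $L=L_{1,0}$. Then $R_a$ has the classical theta basis $\theta_k$, $k\in\mathbb Z/ad\times(\mathbb Z/a)^{g-1}$. The extended Heisenberg group (see [2, Chapter 6] or [8, §1.1]) acts by the ring automorphisms
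$$\lambda\theta_k=\mathbf e(k_1/d)\,\theta_k,\qquad\tau\theta_k=\theta_{k+(a,0,\dots,0)},\qquad\iota\theta_k=\theta_{-k}.$$
The traces of $\iota$ on $R_1,R_2,R_3$ are $\gcd(2,d)$, $2^g$, $\gcd(2,d)$. By (6.1), its trace on $K$ is $1-2^g$ for odd $d$, and $4-2^{g+1}$ for even $d$. For $(g,d)=(3,20)$ this contradicts $\dim K=0$.

Now let $d=3d'$ be odd. On $K$, the operators $\lambda^{d'}$ and $\tau^{d'}$ commute with $\lambda$ and $\tau$, and they define an action of $H=(\mathbb Z/3)^2$. For $(i,j)\not\equiv(0,0)\pmod 3$, the operator $\lambda^{id'}\tau^{jd'}$ has trace $0$ on $R_1,R_2,R_3$, and its cube is the identity. By (6.1), its trace on $K$ is $-d'$. Hence
$$\dim K^H=d'(\chi-8)/9.$$
All elements of $H\iota$ are conjugate to $\iota$. Therefore $\iota$ has trace $1-2^g$ on $K^H$ as well.

On $K^H$ we have $\lambda^{d'}=\tau^{d'}=1$, and the commutator of $\lambda$ and $\tau$ is a primitive $d'$-th root of unity. So $K^H=\mathbb C[\mathbb Z/d']\otimes U$, where the first factor is the Schrödinger representation and $\dim U=(\chi-8)/9$. The involution $\iota$ is the tensor product of $k\mapsto-k$, which has trace $1$, with an involution of $U$. It follows that
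$$2^g-1\le(\chi-8)/9.$$
For $(3,21)$ this reads $7\le1$, and for $(4,45)$ it reads $15\le11$. Both are false. $\square$

We can now state the answer to the Problem of the Introduction.

**Theorem 7.** *Let $g\ge2$ and $p\ge1$. Then*
$$(p+2)\left(2^g-p\left(\tfrac32\right)^g\right)\le d_p(g)\le2^g\,(4p+12)^{(p+1)\lceil\sqrt g\rceil}.$$
*In particular, $\lim_{g\to\infty}d_p(g)^{1/g}=2$ for every $p$. Furthermore,*
$$3\cdot2^g-3\left(\tfrac32\right)^g\le d_1(g)\le3\cdot2^g-2,$$
*and the upper bound is attained for $g=2,3,4$.*

*Proof.* In view of Theorem 3 and Proposition 6, only the first upper bound remains to be proved. Let $h=\lceil\sqrt g\rceil$, and write $g-1=h_1+\dots+h_n$ with $n\le h$ and $1\le h_k\le h$. By Bertrand's postulate, there are distinct primes $\ell_1,\dots,\ell_n$ between $(p+3)^h$ and $(2p+6)^h$. The number (5.8) then satisfies
$$t\le\big(n(2p+6)^h\big)^p\prod_kw_k\le(4p+12)^{ph}\,2^{g-1+n}.$$
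Since $(p+2)2^{n-1}<(4p+12)^h$, we have $(p+2)t<2^g(4p+12)^{(p+1)h}$. Now apply Theorem 5. $\square$

For $p=0$ and $p=1$ we thus know that $d_p(g)\sim(p+2)2^g$. This suggests the following statement, which we have not proved for $p\ge2$.

**Conjecture.** *For every fixed $p$, we have $d_p(g)/2^g\to p+2$ as $g\to\infty$.*

## Appendix

We first state the two results that we quote. We use the threshold $\beta(L)$ of [12] only through them.

**Proposition A1** (Ito [9, Theorems 1.3 and 1.5]). *Let $(A,L)$ be a general polarized abelian variety of dimension $h$ and type $(1,\dots,1,\ell)$, and let $m\ge2$ be an integer. If $\ell\ge\sum_{i=0}^hm^i$, then $\beta(L)<1/m$. If $\ell\ge2^{h+1}-1$, then $L$ is projectively normal, and the homogeneous ideal is generated by quadrics and cubics.*

**Proposition A2** (Caucci [3, Section 3]). *If $\beta(L)<1/(p+2)$, then $L$ is base point free, and $H^1(A,M_L^{\otimes r}\otimes L^a)=0$ for $0\le r\le p+1$ and $a\ge1$.*

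The next lemma is the familiar description of the alcove triangulation by sorted multisets; compare [13].

**Lemma A3.** *For $m\in\Lambda$ and $a\ge1$, the vectors*
$$\left\lfloor\frac{m+(k,\dots,k)}a\right\rfloor,\qquad k=0,\dots,a-1,$$
*form the only clique with $a$ elements and sum $m$. Among all multisets in $\Lambda$ of this size and sum, it is the only one that minimizes $\sum Q(v)$.*

*Proof.* The displayed vectors form a clique, and their sum is $m$ by Hermite's identity. Any clique can be listed in coordinatewise increasing order. Its $i$-th coordinates then form a weakly increasing sequence of integers that differ by at most $1$ and have sum $m_i$. This determines the clique.

The form $Q$ is the sum of the squares of the linear forms $v_i$ and $v_i-v_j$. A sum of squares of $a$ integers with prescribed sum is minimal exactly when the integers differ by at most $1$. This holds for all our linear forms simultaneously if and only if the multiset is a clique. $\square$

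Finally we provide the filtration used in Section 5. Let $A$ be an abelian variety, and let $\mathcal S$ be a finite set of nonempty $A$-valued patterns.

**Lemma A4.** (1) *For $\sigma\in\widehat{\mathcal S}$, every germ $\varphi\in\mathcal J_\sigma$ extends to a germ $\tilde\varphi$ on $A^{1+r}$ that vanishes on $Z_\tau$ for all $\tau\in\widehat{\mathcal S}$ with $\tau\not\subset\sigma$.*

(2) *Let $\mathcal W$ be a vector bundle on $A^{1+r}$. Let $K_\sigma\subset\mathcal W|_{Z_\sigma}$, $\sigma\in\widehat{\mathcal S}$, be subbundles with $K_\tau\subset K_\sigma|_{Z_\tau}$ for $\sigma\subset\tau$. Suppose that near each point there is a frame of $\mathcal W$ in which all $K_\sigma$ are constant. Order $\widehat{\mathcal S}$ by decreasing size, and filter*
$$\mathcal K=\{\Phi\in\mathcal W:\Phi|_{Z_\sigma}\in K_\sigma\text{ for all }\sigma\}$$
*by successive vanishing on the $Z_\sigma$. Then the successive quotients are the sheaves $\mathcal J_\sigma\otimes K_\sigma$.*

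(3) *If, with the frames fixed, the constant subspaces depend holomorphically on a parameter in a disc, then the sheaves $\mathcal K$ form a flat family.*

*Proof.* *ad* (1). Pull $\varphi$ back by the retraction onto $Z_\sigma$ that replaces $x_j$ by $x_0+\sigma(j)$ for $j\in\operatorname{dom}\sigma$. If $\tau$ is compatible with $\sigma$, the retraction maps $Z_\tau$ into $Z_{\sigma\cup\tau}$, where $\varphi$ vanishes. Otherwise $Z_\tau$ does not meet $Z_\sigma$.

*ad* (2). Every $\tau\supsetneq\sigma$ precedes $\sigma$. So restriction to $Z_\sigma$ embeds the corresponding quotient in $\mathcal J_\sigma\otimes K_\sigma$. Conversely, let $\varphi\in\mathcal J_\sigma$, and let $w$ be a constant vector in $K_\sigma$. Then $\tilde\varphi w$ vanishes on $Z_\tau$ for $\tau\not\subset\sigma$, and in particular for all $\tau$ preceding $\sigma$. For $\tau\subset\sigma$ it takes values in $K_\tau$. Thus it is a preimage of $\varphi w$.

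*ad* (3). The proof of (2) applies on the product with the disc, with $w$ depending on the parameter. The successive quotients are flat over the disc, and their formation commutes with restriction to a fibre. Hence the same is true of $\mathcal K$. $\square$

**Corollary A5.** *Suppose that all values of the patterns in $\mathcal S$ lie in a finite set $\Sigma\subset A$, and let $\mathcal L$ be a line bundle on $A^{1+r}$. For a $\Sigma$-valued pattern $\sigma$, possibly empty, let $\mathcal I_\sigma\subset\mathcal O_{Z_\sigma}$ be the ideal of*
$$\bigcup_{j\notin\operatorname{dom}\sigma}\{x_j-x_0\in\Sigma\}.$$
*If $H^1(Z_\sigma,\mathcal I_\sigma\otimes\mathcal L)=0$ for all such $\sigma$, then $H^1(\mathcal I_{Z(\mathcal S)}\otimes\mathcal L)=0$.*

*Proof.* Apply Lemma A4(2) to the set of all one-element $\Sigma$-valued patterns and to $\mathcal W=\mathcal L$. Take $K_\sigma=0$ if $\sigma$ contains a member of $\mathcal S$, and $K_\sigma=\mathcal L|_{Z_\sigma}$ otherwise. $\square$
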